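\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,lmodern}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{fact}[definition]{Fact}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{corollaryintro}[theoremintro]{Corollary}
\newtheorem{propositionintro}[theoremintro]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rec}{\mathcal{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\D}{\mathrm{D}}
\DeclareMathOperator{\id}{id}
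\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}

\title[Partially hyperbolic diffeomorphisms with smooth distributions]{Partially hyperbolic diffeomorphisms with smooth distributions and center of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an accessible, volume-preserving, partially hyperbolic diffeomorphism with smooth stable and unstable distributions is smoothly conjugate to an affine map of a double coset manifold $\Gamma\backslash G/H$, as soon as the Levi form of $E^s\oplus E^u$ is non-degenerate at one point. All dimensions are arbitrary, and nothing is assumed about the center. The same conclusion holds if non-degeneracy is replaced by the existence of an invariant rigid geometric structure. When the center is smooth, it is enough to assume that all points are non-wandering instead of asking for an invariant volume. In that case we also show, without any non-degeneracy, that the splitting is locally homogeneous transversally to a canonical foliation tangent to $E^s\oplus E^u$. A real-analytic example shows that this last result fails without recurrence.
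\end{abstract}

\maketitle

\section{Introduction}

The invariant distributions of a hyperbolic dynamical system are usually only H\"older continuous. They are smooth for the systems built from Lie groups, and a long line of work asks whether this property singles out these systems. Ghys \cite{ghys} answered the question for Anosov flows in dimension three, Benoist, Foulon and Labourie \cite{bfl} for contact Anosov flows, and Benoist and Labourie \cite{bl} for transitive Anosov diffeomorphisms preserving a connection or a symplectic form. The starting point of this paper is the following counterpart for partially hyperbolic diffeomorphisms.

\begin{theorem}[Mion-Mouton \cite{mm}]\label{thmMM}
Let $f$ be a partially hyperbolic diffeomorphism of a closed, connected, orientable three-manifold. Assume that $E^s$, $E^c$ and $E^u$ are smooth, that $E^s\oplus E^u$ is contact, and that every point is non-wandering. Then, up to a finite power or a finite cover, $f$ is smoothly conjugate to a time map of an algebraic Anosov flow on a quotient of $\widetilde{\mathrm{SL}}_2(\R)$, or to an affine automorphism of a Heisenberg nilmanifold.
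\end{theorem}

In all these results the center has dimension at most one. Many algebraic systems have a larger center: frame flows, Weyl chamber flows, translations on quotients of simple Lie groups, automorphisms of nilmanifolds. We treat here centers of any dimension.

\subsection{Principal results}

Throughout the paper, $M$ is a closed connected manifold.

\begin{definition}
A smooth diffeomorphism $f$ of $M$ is \emph{partially hyperbolic} if there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s$ and $E^u$ non-zero, and an integer $j\geq1$, such that
\[
\|\D f^jv^s\|<1<\|\D f^jv^u\|\quad\text{and}\quad\|\D f^jv^s\|<\|\D f^jv^c\|<\|\D f^jv^u\|
\]
for all unit vectors $v^i\in E^i$ based at a same point. It is \emph{accessible} if any two points are joined by a finite concatenation of paths, each lying in a leaf of the stable foliation $W^s$ or of the unstable foliation $W^u$.
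\end{definition}

We allow $E^c=0$, so that Anosov diffeomorphisms are included.

\begin{definition}\label{defalg}
We call $f$ \emph{algebraic} if there are a Lie group $G$, a closed subgroup $H$, a discrete subgroup $\Gamma$ acting freely, properly and cocompactly on $G/H$, and an element $g\in G$ normalizing $\Gamma$, such that $f$ is smoothly conjugate to the affine map
\[
\Gamma x\in\Gamma\backslash G/H\mapsto\Gamma gx\in\Gamma\backslash G/H,
\]
the conjugacy sending $E^s$ and $E^u$ to $G$-invariant distributions.
\end{definition}

The group $G$ may be disconnected, which accounts for automorphisms of nilmanifolds. The group $H$ may be non-compact, as it already is for the flows of Ghys appearing in Theorem \ref{thmMM}.

When $E^s$ and $E^u$ are smooth, the Lie bracket induces at each point the \emph{Levi form}
\[
E^s_x\times E^u_x\to T_xM/(E^s_x\oplus E^u_x).
\]
It is \emph{non-degenerate} at $x$ if no non-zero vector of either factor pairs trivially with the whole other factor. If $E^s\oplus E^u$ is contact, then $f$ is accessible and the Levi form is everywhere non-degenerate. Both properties also hold for the right translation by $\exp Z$ on a compact quotient of a connected simple Lie group, whenever $\operatorname{ad}Z$ is non-zero and diagonalizable over $\R$. Indeed, $E^s\oplus E^u$ generates an ideal, and the Killing form satisfies $B(Z,[v,w])=B([Z,v],w)$.

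\begin{theoremintro}\label{thmA}
Let $f$ be an accessible partially hyperbolic diffeomorphism of $M$ such that $E^s$ and $E^u$ are smooth and the Levi form is non-degenerate at some point. Assume that
\begin{itemize}
\item either $f$ preserves a smooth volume,
\item or $E^c$ is smooth and the non-wandering set $NW(f)$ equals $M$.
\end{itemize}
Then $f$ is algebraic.
\end{theoremintro}

There is no assumption of bunching or of dynamical coherence, and in the first case $E^c$ is only continuous. If $E^s$ and $E^u$ are lines and $E^c\neq0$, the hypothesis on the Levi form follows from accessibility.

The product of an accessible system with an Anosov diffeomorphism has a degenerate Levi form. Our second result says that, for a smooth splitting, hyperbolic fibers of this kind are the only possible obstruction.

\begin{theoremintro}\label{thmB}
Let $f$ be an accessible partially hyperbolic diffeomorphism of $M$ such that $E^s$, $E^c$ and $E^u$ are smooth and $NW(f)=M$. There are canonical smooth invariant subbundles $K^s\subset E^s$ and $K^u\subset E^u$ with the following properties.
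\begin{enumerate}
\item The distributions $K=K^s\oplus K^u$, $E^s\oplus K^u$ and $K^s\oplus E^u$ are integrable.
\item Near every point, the splitting projects to the local leaf space of $K$. The projected splittings are all locally isomorphic to one real-analytic model, whose Lie algebra of Killing fields is finite-dimensional and transitive.
\item If $K=0$, then $f$ is algebraic and $E^c$ is $G$-invariant.
\end{enumerate}
\end{theoremintro}

Our third result belongs to the program of D'Ambra and Gromov \cite{dg}, who proposed to classify the rigid geometric structures having a large automorphism group. It allows any degeneracy of the Levi form. Geometric structures are of algebraic type, and their rigidity is understood in the sense of Gromov (see Paragraph \ref{parstruct}).

\begin{theoremintro}\label{thmC}
Let $f$ be an accessible partially hyperbolic diffeomorphism of $M$ such that $E^s$ and $E^u$ are smooth. Assume that
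\begin{itemize}
\item either $f$ preserves a smooth volume and a smooth rigid geometric structure,
\item or $f$ preserves a smooth linear connection and $NW(f)=M$.
\end{itemize}
Then $f$ is algebraic.
\end{theoremintro}

The Levi form does not depend continuously on $f$ in the $\mathcal C^1$-topology. Theorem \ref{thmB} nevertheless yields the following rigidity statement, which applies for instance around the translations described above.

\begin{corollaryintro}\label{corD}
Let $f_0$ satisfy the hypotheses of Theorem \ref{thmA}. If $f$ is a smooth diffeomorphism sufficiently $\mathcal C^1$-close to $f_0$, whose three invariant distributions are smooth and such that $NW(f)=M$, then $f$ is algebraic.
\end{corollaryintro}

Finally, the hypothesis $NW(f)=M$ cannot be removed from Theorems \ref{thmB} and \ref{thmC}.

\begin{propositionintro}\label{propE}
There is an accessible partially hyperbolic diffeomorphism of a closed five-manifold, with real-analytic splitting and one-dimensional center, which preserves a linear connection and whose Levi form vanishes exactly on a non-empty hypersurface.
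\end{propositionintro}

Our theorems turn the classification of these systems into a problem on Lie groups. We do not list the triples $(G,H,\Gamma)$ that occur, as is done in \cite{ghys,bfl,bl,mm} in their respective settings; for a general center, this runs into the existence problem for compact quotients of homogeneous spaces. We do not describe the dynamics along the leaves of $K$ either.

In dimension three, other classification results are due to Carrasco, Pujals and Rodriguez Hertz \cite{cpr}, Allout and Moghaddamfar \cite{am}, and Falbel, Mion-Mouton and Veloso \cite{fmv}. Leguil, Xu and Zhang \cite{lxz} recently treated the conservative three-dimensional case under weak regularity assumptions, and they point out that in higher dimensions even the appropriate models are unclear. In higher dimensions, the closest works after \cite{bfl,bl} are those of Fang \cite{fang} on five-dimensional Anosov flows and of Almeida \cite{almeida} on Anosov actions of $\R^k$. The latter obtains affine models as in Definition \ref{defalg}, under hypotheses such as an invariant pseudo-Riemannian metric. In both, the center is tangent to the orbits of the action.

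\subsection{The geometric structure defined by the stable and unstable foliations}

As in \cite{bfl,bl,mm}, we show that an invariant structure is locally homogeneous on a dense open set $\Omega$, that $\Omega=M$, and that the structure is complete. In these works the last two steps rest on the geodesics of an invariant connection, or on a Cartan connection and a list of local models. None of these tools is available in Theorems \ref{thmA} and \ref{thmB}.

The rigidity comes instead from an analogy with CR geometry. A point $x$ determines a submanifold of the local space of unstable leaves, namely the projection of $W^s_{loc}(x)$. This is the analog of a Segre variety, and under a non-degeneracy condition its jets determine $x$. Automorphisms are then determined by a finite jet, by the method of Segre sets of Baouendi, Ebenfelt and Rothschild \cite{ber} (see also \cite{zaitsev}, and \cite{tanaka,merker} for pairs of foliations).

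The global arguments rest on one principle. We attach to each unstable leaf \emph{finite-dimensional} spaces of functions and of one-forms, which local automorphisms respect. In such a space, convergence near one point implies convergence on the whole leaf. The contraction of the leaves by $f^{-1}$ therefore gives control up to the boundary of $\Omega$, and up to infinity, without any knowledge of the local model.

\subsection{Organization of the paper}
Section \ref{secpairs} contains the local geometry of pairs of foliations. We construct $\Omega$ in Section \ref{secquasi} and study its local model in Section \ref{secmodel}. We prove that $\Omega=M$ in Section \ref{secglobal}, and completeness in Section \ref{seccomplete}. The results stated above are deduced in Section \ref{secconclusion}.

\subsection*{Conventions and notations}
Smooth means $\mathcal C^\infty$, analytic means real-analytic, and a volume is a positive density. We write $d=\dim E^u$, and $W^u_\varepsilon(x)$ is the closed ball of radius $\varepsilon$ around $x$ in its leaf. Each statement about $E^u$ has a \emph{mirror} statement about $E^s$, obtained by replacing $f$ by $f^{-1}$, and we prove only one of the two. The unstable leaves of $f$ are diffeomorphic to $\R^d$, so any compact subset of a leaf lies in one plaque of a foliation box.

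\section{Pairs of foliations}\label{secpairs}

\begin{definition}
A \emph{pair} on an $n$-manifold $N$ consists of two smooth integrable distributions $E^s$, $E^u$ with $E^s\cap E^u=0$. An \emph{enhanced pair} is a pair together with a smooth complement $E^c$ of $E^s\oplus E^u$ such that
\begin{equation}\label{eqenh}
[E^u,E^c]\subset E^c\oplus E^u\quad\text{and}\quad[E^s,E^c]\subset E^s\oplus E^c.
\end{equation}
\end{definition}

A smooth partially hyperbolic splitting is an enhanced pair. Indeed, the $E^s$-component of the bracket is an invariant tensor $T\colon E^u\times E^c\to E^s$. Hence $\|\D f^{-j}T(v,w)\|\leq C\|\D f^{-j}v\|\,\|\D f^{-j}w\|$ for all $j\geq0$, and domination forces $T=0$.

\subsection{Accessibility}

An \emph{$su$-field} is a complete vector field tangent to $E^s$ or to $E^u$. By Sussmann's orbit theorem \cite[Theorem 4.1]{sussmann}, the orbits of the group generated by the flows of $su$-fields are immersed submanifolds. Their tangent spaces are spanned by the fields $\Psi_*Y$, where $\Psi$ is in the group and $Y$ is an $su$-field. Composing the flows of $n$ such fields gives the following.

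\begin{fact}\label{factsuss}
Let $x$ be a point of an accessible pair. There is a family $(\Phi_\tau)_{\tau\in\R^n}$ of compositions of flows of a fixed list of $su$-fields, with times depending smoothly on $\tau$, such that $\Phi_0=\id$ and $\tau\mapsto\Phi_\tau(x)$ is a local diffeomorphism at $0$.
\end{fact}

In particular, the lift of an accessible pair to the universal cover has open accessibility classes, and is thus accessible. The next lemma is a variant of the covering criterion used in \cite{mm}.

\begin{lemma}\label{lemcover}
Let $p\colon N'\to N$ be a local diffeomorphism from a Hausdorff manifold to an accessible pair. If every smooth path contained in a leaf of $E^s$ or $E^u$ lifts from every preimage of its origin, then $p$ is a covering map.
\end{lemma}
\begin{proof}
The $su$-fields pull back to complete vector fields, so the $\Phi_\tau$ lift to diffeomorphisms $\Phi'_\tau$ of $N'$. For a small ball $B$ around $0$, the map $(\tau,x')\mapsto\Phi'_\tau(x')$ is a diffeomorphism from $B\times p^{-1}(x)$ onto the preimage of the neighbourhood $\{\Phi_\tau(x)\mid\tau\in B\}$ of $x$.
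\end{proof}

\subsection{Transverse jets}\label{parjets}

A \emph{transverse chart} is a local submersion $\pi$ from $N$ to $\R^q$ with $\Ker\D\pi=E^u$. Its germ can be continued along any path in a leaf of $E^u$. The bundle $\nu=TN/E^u$ has a flat connection along these leaves, the Bott connection, for which $\D\pi$ is a parallel trivialization. The \emph{Levi map} is
\[
J^\pi(x)=(\pi(x),\D\pi(E^s_x))\in\R^q\times\mathrm{Gr}(\R^q).
\]
Its derivative along $v\in E^u$ is given by the Levi form evaluated on $v$. So the Levi form is non-degenerate at $x$ if and only if $J^\pi$ and its mirror are immersive at $x$.

An enhanced pair has finer invariants. Let $D_1,\dots,D_q$ be the sections of $E^s\oplus E^c$ that project to the coordinate fields of $\R^q$. Let $P$ be the matrix, in this frame, of the projection onto $E^s$ along $E^c$. We set
\[
\Lambda^\pi_k=(D_{i_1}\cdots D_{i_l}P)_{0\leq l\leq k,\ 1\leq i_1,\dots,i_l\leq q}\quad\text{and}\quad J^\pi_k=(\pi,\Lambda^\pi_k),
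\]
so that $\Lambda^\pi_k$ takes values in a vector space $V_k$.

Let $J$ be the Levi map or one of the $J_k$. For an isomorphism $\varphi$ of the structure and a local diffeomorphism $\psi$ of $\R^q$, we have
\begin{equation}\label{eqnat}
J^\pi\circ\varphi=J^{\pi\circ\varphi},\qquad J^{\psi\circ\pi}=\hat\psi\circ J^\pi,\qquad\text{where }\hat\psi(b,z)=(\psi(b),j^\kappa_b\psi\cdot z).
\end{equation}
For the Levi map, $\kappa=1$ and the action is the usual one. For $J_k$ we have $\kappa=k+1$, and \emph{the jet of $\psi$ acts on $V_k$ by an invertible linear map}, depending analytically on this jet. This follows from the Leibniz rule, since $P$ is replaced by $\D\psi\,P\,\D\psi^{-1}$ and $D_i$ by $\sum_l(\D\psi^{-1})_{li}D_l$.

\begin{definition}
For an enhanced pair, let $K^u_x=\bigcap_k\Ker\D_xJ^\pi_k\subset E^u_x$, let $K^s_x\subset E^s_x$ be its mirror, and let $K_x=K^s_x\oplus K^u_x$. The enhanced pair is \emph{reduced} if $K=0$ everywhere.
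\end{definition}

By \eqref{eqnat}, these spaces do not depend on $\pi$ and are preserved by isomorphisms. Since $J_0^\pi$ determines the Levi map, $K_x=0$ wherever the Levi form is non-degenerate.

\subsection{Reductions}

A \emph{reduction} is a submersion $\delta\colon N\to N'$ between enhanced pairs whose differential sends each distribution onto the corresponding one, and is injective on $E^c$.

\begin{lemma}\label{lemred}
Let $\delta\colon N\to N'$ be a reduction, let $\pi'$ be a transverse chart of $N'$ with values in $\R^{q'}$, and let $\pi=(\pi'\circ\delta,\pi'')$ be a transverse chart of $N$.
\begin{enumerate}
\item $\D\delta(D_i)$ equals $D'_i$ if $i\leq q'$, and $0$ otherwise.
\item $J^{\pi'}_k\circ\delta=\ell\circ J^\pi_k$, where $\ell$ is the projection onto the coordinates all of whose indices are at most $q'$.
\item $\Ker\D\delta\subset K$, with equality if $N'$ is reduced.
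\end{enumerate}
\end{lemma}
\begin{proof}
1. The vectors to be compared lie in $E^s\oplus E^c$ and have the same image by $\D\pi'$.

2. By the first assertion, $P'\circ\delta$ is the upper left block of $P$. We differentiate this identity along the $D_i$ for $i\leq q'$.

3. The kernel splits as $L^s\oplus L^u$. Let $Y$ be a section of $L^u$. Its flow preserves $E^s\oplus E^u$, which is the preimage of a distribution of $N'$, and it preserves $E^c\oplus E^u$ by \eqref{eqenh}. Hence $YP=0$. Moreover $[Y,D_i]$ lies in $L^u$, because $D_i$ is projectable by $\pi$ and by $\delta$. By induction on $k$, all sections of $L^u$ thus annihilate $J^\pi_k$, that is $L^u\subset K^u$. Conversely, the second assertion shows that $\D\delta$ maps $K^u$ into the corresponding space of $N'$.
\end{proof}

Consequently, \emph{two reductions to reduced enhanced pairs, defined near a same point, differ near this point by an isomorphism}.

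\begin{lemma}\label{lemexist}
Near every point of a dense open set, an enhanced pair has a reduction onto a reduced one.
\end{lemma}
\begin{proof}
The dimensions of $K^s$ and $K^u$ are upper semi-continuous, hence locally constant on a dense open set. There, $K^u$ is locally equal to $\Ker\D J^\pi_k$ for $k$ large, so it is smooth and integrable.

If $Y$ is a section of $K^u$, then $[Y,D_i]$ lies in $E^u$ and annihilates every $\Lambda^\pi_k$, so it lies in $K^u$. Since $YP=0$, we get $[K^u,E^i]\subset E^i+K^u$ for $i=s,c,u$. Together with the mirror statement, this gives
\[
[K^s,K^u]\subset(E^s+K^u)\cap(E^u+K^s)=K.
\]
Hence $K$ is integrable, and the three distributions project to an enhanced pair $N'$ on its local leaf space.

The same construction applies on a dense open subset of $N'$. The composite reduction has its kernel in $K$ by Lemma \ref{lemred}, so this subset of $N'$ is reduced.
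\end{proof}

\subsection{Finite determination}

A \emph{formal automorphism} at $x$ is the Taylor series of a local diffeomorphism that fixes $x$ and preserves the structure to infinite order at $x$. The structure is \emph{finitely determined} at $x$ if, for some $m$, the only formal automorphism with trivial $m$-jet is the identity. The following proof adapts the method of \cite{ber}.

\begin{proposition}\label{propfinite}
Consider a pair whose Levi form is non-degenerate at $x$, or an enhanced pair with $K_x=0$. If $E^s\oplus E^u$ is bracket-generating at $x$, then the structure is finitely determined at $x$.
\end{proposition}
\begin{proof}
We work with formal series, in coordinates centered at $x$. Let $\varphi$ be a formal automorphism. Given a formal map $e\colon(\R^n,0)\to(N,x)$, we call $\varphi$ \emph{$l$-trivial along $e$} if $(\partial^I(\varphi-\id))\circ e=0$ for $|I|\leq l$.

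Let $J^\pi$ be one of the maps of Paragraph \ref{parjets} which is immersive at $x$, and let $R$ be a local left inverse of it. We have $\pi\circ\varphi=\psi\circ\pi$ for a formal diffeomorphism $\psi$, and \eqref{eqnat} gives $\varphi=R\circ\hat\psi\circ J^\pi$. Suppose that $\varphi$ is $(l+\kappa)$-trivial along $e$, and that $\pi\circ e'=\pi\circ e$. Then $\psi$ is $(l+\kappa)$-trivial along $\pi\circ e'$. So $\hat\psi$ is $l$-trivial along $J^\pi\circ e'$, and $\varphi$ is $l$-trivial along $e'$. The mirror statement holds too, and we take the same $\kappa$ for both.

Choose iterated brackets $Y_1,\dots,Y_n$ of $su$-fields, of lengths $w_1,\dots,w_n$, forming a basis at $x$. The corresponding commutators of flows satisfy $C^i_t=\id+t^{w_i}Y_i+O(t^{w_i+1})$. For $e(t)=C^1_{t_1}\circ\dots\circ C^n_{t_n}(x)$ we thus have
\[
\partial_{t_i}e=t_i^{w_i-1}\big(w_iY_i(x)+O(t)\big),
\]
and the Jacobian determinant of $e$ is a non-zero series. The map $e$ is obtained from the constant map $x$ by a finite number $a$ of moves along leaves. If the $a\kappa$-jet of $\varphi$ is trivial, the previous paragraph therefore gives $(\varphi-\id)\circ e=0$.

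Finally, if a series $F$ satisfies $F\circ e=0$, then so do its partial derivatives, by the chain rule and because the Jacobian of $e$ is non-zero. By induction all derivatives of $F$ vanish at $x$. Hence $\varphi=\id$.
\end{proof}

\section{Quasi-homogeneity of the structure}\label{secquasi}

\subsection{Geometric structures with a dense orbit}\label{parstruct}

Let $F^rN$ be the bundle of $r$-jets at $0$ of local diffeomorphisms from $\R^n$ to $N$. Its structure group $\GL^r$ is real algebraic. We denote by $\phi^{(r)}$ and $\xi^{(r)}$ the lifts to $F^rN$ of a local diffeomorphism $\phi$ and of a vector field $\xi$.

A \emph{geometric structure} is a smooth equivariant map $\sigma$ from some $F^{r_0}N$ to a smooth real algebraic variety on which $\GL^{r_0}$ acts algebraically. Distributions, volumes, connections and finite unions of structures are examples. For $r\geq r_0$, the $(r-r_0)$-jet of $\sigma$ read in a frame defines a structure $\sigma^r$ on $F^rN$. Following Gromov \cite{gromov}, $\sigma$ is \emph{rigid} if, for all large $r$, the stabilizer in $\GL^{r+1}$ of every value of $\sigma^{r+1}$ injects into $\GL^r$. Connections are rigid, and rigid structures are finitely determined at every point. Rigidity and finite determination both persist when further data are added to the structure. A \emph{Killing field} is a local vector field whose flow preserves $\sigma$.

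We need Gromov's open-dense theorem with finite determination in place of rigidity. We include a proof, which follows ideas of \cite{singer,gromov}.

\begin{proposition}\label{propgromov}
Let $\sigma$ be a geometric structure on $N$, finitely determined at a point $o$ whose orbit $X$ under local automorphisms is dense.
\begin{enumerate}
\item $X$ is open. For $r$ large, it is the set of points over which $\sigma^r$ takes the same values as over $o$.
\item $X$ has an analytic atlas for which $\sigma$, its local automorphisms and its Killing fields are analytic.
\item On $X$, the Killing fields form a locally constant sheaf of finite-dimensional Lie algebras, and they span every tangent space. There is an analytic family $(g_z)$ of local automorphisms, indexed by the points $z$ near $o$ and defined on a fixed neighbourhood of $o$, with $g_z(o)=z$ and $g_o=\id$.
\item The automorphisms of a connected structure that is everywhere locally isomorphic to $X$ form a Lie transformation group.
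\end{enumerate}
\end{proposition}
\begin{proof}
Fix a chart at $o$, defining frames $e_r\in F^r_oN$. The $\GL^r$-orbit of $\sigma^r(e_r)$ is locally closed because the action is algebraic, and its closure contains the image of $\sigma^r$ because $X$ is dense. So the level set $P^r$ of $\sigma^r$ through $e_r$ is a principal bundle over an open set $X_r\supset X$, with algebraic structure group $H^r$ and tangent spaces $\Ker\D\sigma^r$.

For fixed $i$, the images of the $H^r$ in $\GL^i$ form a decreasing sequence of closed subgroups with finitely many components. They are thus eventually equal to a group $H_i$. The maps $H_{i+1}\to H_i$ are onto, so $H_i$ is the group of $i$-jets of formal automorphisms at $o$. We fix $m\geq r_0$ such that $H_{m+1}\to H_m$ is injective, and then any $r$ large enough for $H^r$ to project onto $H_{m+1}$. The image $P$ of $P^r$ in $F^{m+1}N$ is a principal $H_{m+1}$-bundle over $X_r$. It is preserved by local automorphisms, and $\sigma^{m+1}$ is constant on it.

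Let $\theta$ be the canonical form of $F^{m+1}N$. At the jet of $\phi$, it is the projection to $TF^mN$ followed by $(\D\phi^{(m)})^{-1}$, and it takes values in $T_{\id}F^m\R^n$. It is preserved by the lifts of all diffeomorphisms, and the structure group changes it by constant linear maps. Two local sections with the same pullback of $\theta$ are equal. Indeed, the $\R^n$-component of $\theta$ shows that they agree at order one. If they agree at order $i-1$, they differ at order $i$ by a symmetric tensor, whose contractions with tangent vectors appear in the difference of the pullbacks.

By the choice of $m$, the form $\omega=\theta|_P$ is injective on each tangent space. Any $p\in P$ over $X$ is equal to $\phi^{(m+1)}(e_{m+1})$ for some $\phi$ preserving $\sigma$ to infinite order at $o$. The differential of $\phi^{(r)}$ at $e_r$ preserves $\Ker\D\sigma^r$. Hence that of $\phi^{(m+1)}$ maps $T_{e_{m+1}}P$ onto $T_pP$, and it respects $\theta$ and $d\theta$. The image of $\omega_p$, and the expression of $d\omega_p$ in terms of $\omega_p$, are therefore independent of $p$. By density this holds on all of $P$. Thus $(P,\omega)$ is locally isomorphic to a Lie group with its Maurer--Cartan form.

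A local diffeomorphism of $P$ preserving $\omega$ preserves the tangent spaces of the fibers, so it locally covers a diffeomorphism $\phi$. It equals $\phi^{(m+1)}$ by the property of sections stated above, and so $\phi$ preserves $\sigma$. The local automorphisms of $\sigma$ on $X_r$ therefore correspond to the local left translations of $P$, and the Killing fields to the right-invariant fields. This gives $X_r=X$ and the third assertion. The group $H_{m+1}$ acts analytically on $P$, so $X=P/H_{m+1}$ is analytic. The structure $\sigma$ is analytic because it is invariant under a transitive analytic local action.

For the last assertion, the bundle $P$ over the given manifold has finitely many components. The automorphisms are the diffeomorphisms of $P$ preserving the parallelism $\omega$ and commuting with $H_{m+1}$, and \cite[Theorem I.3.2]{kobayashi} applies.
\end{proof}

\subsection{Recurrence}

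\emph{Until the end of Section \ref{seccomplete}, $f$ is an accessible partially hyperbolic diffeomorphism of $M$ with $E^s$ and $E^u$ smooth and $NW(f)=M$.} The last condition is automatic if $f$ preserves a volume. Let $\Rec$ be the set of points that are recurrent for both $f$ and $f^{-1}$ and have a dense orbit. The first assertion below is due to Brin \cite{brin}.

\begin{lemma}\label{lembrin}
\begin{enumerate}
\item The set $\Rec$ is residual.
\item A non-empty invariant open set contains the stable and unstable leaves of all points of $\Rec$.
\item $E^s\oplus E^u$ is bracket-generating on a dense open set.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $NW(f)=M$, the points that are recurrent in both directions form a residual set. Let $O$ be a non-empty invariant open set. If such a point lies in $O$, then so do its stable and unstable leaves, since their points have iterates arbitrarily close to it. This proves the second assertion.

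A composition $\Phi$ of flows of $su$-fields defines a broken path from $x$ to $\Phi(x)$. For $x$ in a residual set, all corners of this path are recurrent in both directions. If moreover $x\in O$, the whole path then lies in $O$. Hence $\Phi(O)\subset\overline O$, and $O$ is dense by accessibility. Baire's theorem gives the first assertion.

Now let $O$ be the invariant open set where the Lie algebra generated by $E^s\oplus E^u$ has maximal rank. This algebra defines a foliation of $O$. Take the family of Fact \ref{factsuss} at a point $x\in O$. After moving $x$ slightly, the broken path of $\Phi_0$ lies in $O$, and so does that of $\Phi_\tau$ for $\tau$ small. The leaf of $x$ thus contains an open set, and the rank is $\dim M$.
\end{proof}

\subsection{The open set $\Omega$}

We assume from now on that one of the following holds.
\begin{itemize}
\item[(V1)] $f$ preserves a volume, and the Levi form is non-degenerate somewhere.
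\item[(V2)] $f$ preserves a volume and a rigid geometric structure.
\item[(V3)] $f$ preserves a linear connection.
\item[(S)] $E^c$ is smooth.
\end{itemize}
We refer to the first three as the cases (V). In these cases, $\sigma$ denotes the union of the pair $(E^s,E^u)$ with the listed invariant structures. In the case (S), $\sigma$ is the enhanced pair $(E^s,E^c,E^u)$. We fix $x_0\in\Rec$.

In the cases (V), $\sigma$ is finitely determined at $o=x_0$. This follows from rigidity for (V2) and (V3), and from Lemma \ref{lembrin} and Proposition \ref{propfinite} for (V1). We let $\Omega=X$ be the open orbit given by Proposition \ref{propgromov}.

In the case (S), consider the points near which $\sigma$ has a reduction onto a reduced and bracket-generating enhanced pair. By Lemmas \ref{lemexist} and \ref{lembrin}, they form an invariant open set containing $x_0$. We cover it by countably many such reductions. Let $N$ be the disjoint union of their images, and let $o\in N$ be an image of $x_0$. If $\delta$ is a reduction, then so is $\delta\circ f^j$. By Lemma \ref{lemred}, the orbit $X$ of $o$ under the local automorphisms of $N$ therefore contains all images of the points $f^j(x_0)$, and is dense. Propositions \ref{propfinite} and \ref{propgromov} thus apply to $X$. We let $\Omega$ be the set of points of $M$ near which $\sigma$ has a reduction to $X$.

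In all cases, $\Omega$ is a non-empty invariant open set. It therefore contains the stable and unstable leaves of all points of $\Rec$.

\section{The local model}\label{secmodel}

The only dynamical property of $X$ that we use is the following.

\begin{lemma}\label{lemcontr}
There is a local automorphism $h$ of $X$ fixing $o$ such that $\|\D_oh|_{E^u}\|<1$.
\end{lemma}
\begin{proof}
Let $\delta$ be the identity in the cases (V), and a reduction with $\delta(x_0)=o$ in the case (S). Take arbitrarily large integers $j$ such that $x_j=f^{-j}(x_0)$ tends to $x_0$. Near $x_0$ we have $\delta\circ f^{-j}=\varphi_j\circ\delta$ for a local automorphism $\varphi_j$ of $X$, and $\|\D_o\varphi_j|_{E^u}\|\to0$. We take $h=g_{\delta(x_j)}^{-1}\circ\varphi_j$ for $j$ large.
\end{proof}

We denote by $\Delta$ a small open disc around $o$ in its unstable leaf, such that $h(\overline\Delta)\subset\Delta$ and $h^j\to o$ on $\overline\Delta$.

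\subsection{Volume along the leaves}

\begin{lemma}\label{lemvol}
In the cases (V), each unstable leaf of $M$ carries a smooth volume form $\mu$, defined up to a constant factor. These forms are analytic in $\Omega$, and local automorphisms of $\sigma$ preserve them up to constant factors.
\end{lemma}
\begin{proof}
In the cases (V1) and (V2), we divide the invariant volume by a volume on $\nu$ that is parallel along the leaf, and we orient the leaf.

In the case (V3), the connection defines an invariant tensor $T\colon E^u\times E^u\to\nu$ by $T(v,w)=\nabla_vw\bmod E^u$. As $\|\D f^{-j}T(v,w)\|\leq C\|\D f^{-j}v\|\,\|\D f^{-j}w\|$, domination gives $T=0$. So $\nabla$ induces a connection on $\Lambda^dE^u$ along the leaves. Its curvature is an invariant two-form on $E^u$, which vanishes because $f^{-1}$ contracts $E^u$. We take for $\mu$ a parallel form.
\end{proof}

For $x\in\Omega$, let $\q_x$ be the Lie algebra of germs of Killing fields at $x$ whose value at $x$ lies in $E^u$. These fields project to the local leaf space, so they are tangent to the leaf of $x$.

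\begin{lemma}\label{lemone}
In the cases (V), for each $x\in\Omega$ there is $w\in\Lambda^d\q_x$ such that $\mu(w)=1$ on a neighbourhood of $x$ in its leaf.
\end{lemma}
\begin{proof}
By homogeneity we may take $x=o$. The functions $\mu(w)$ form a finite-dimensional space of analytic functions on $\Delta$, stable under composition with $h$. Since $\q_o$ spans $E^u_o$, this space contains a function $u$ with $u(o)=1$. It then contains $\lim u\circ h^j=1$.
\end{proof}

\subsection{A closed model for enhanced pairs}

In this paragraph we are in the case (S). We fix $k$ such that $J_{k-1}$ is immersive at $o$, hence on all of $X$. Let $q'$ be the codimension of $E^u$ in $X$, and let $V$ be the target of the maps $\Lambda^\pi_k$ of $X$.

\begin{fact}\label{facttaut}
A local diffeomorphism $\varphi$ of $X$ such that $J_k^{\pi_1}=J_k^{\pi_2}\circ\varphi$, for some transverse charts $\pi_1$ and $\pi_2$, is an automorphism.
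\end{fact}
\begin{proof}
It preserves $E^u$ because $\pi_1=\pi_2\circ\varphi$. The derivatives $D_iJ_{k-1}$ are read from $J_k$, and $J_{k-1}$ is immersive, so $\varphi$ maps one frame $(D_i)$ to the other. It also matches the matrices $P$.
\end{proof}

\begin{proposition}\label{propmodel}
There are a ball $B\subset\R^{q'}$ and a non-empty \emph{closed} analytic submanifold $\X$ of $B\times V$, endowed with an analytic enhanced pair locally isomorphic to $X$, such that the projection $\X\to B$ is a transverse chart whose map $J_k$ is the inclusion.
\end{proposition}
\begin{proof}
Let $\pi_0$ be an analytic transverse chart with $\pi_0(o)=0$, and write $J=J_k^{\pi_0}=(\pi_0,\Lambda)$. We take $\Delta$ small enough for $\Lambda$ to embed a neighbourhood of $\overline\Delta$ in the leaf. For a local automorphism $g$, we define $\bar g$ by $\pi_0\circ g=\bar g\circ\pi_0$.

By \eqref{eqnat}, there is $A\in\GL(V)$ with $\Lambda\circ h=A\circ\Lambda$ on $\overline\Delta$. It fixes $\Lambda(o)$, and $A^j\to0$ on the set $\Lambda(\overline\Delta)-\Lambda(o)$, hence on its linear span. The compact set $\Lambda(\overline\Delta\setminus h(\Delta))$ misses $\Lambda(o)$, so its images by $A^{-j}$ leave every compact subset of $V$. In any given ball, the increasing union
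\[
\Sigma=\bigcup_{j\geq0}A^{-j}\Lambda(\Delta)
\]
therefore coincides with both $A^{-j}\Lambda(\Delta)$ and $A^{-j}\Lambda(\overline\Delta)$ for $j$ large. Thus $\Sigma$ is a closed analytic submanifold of $V$.

Proposition \ref{propgromov} gives an analytic family $(g_b)_{b\in B}$ of automorphisms, defined near $\overline\Delta$ if $\Delta$ is small, with $\pi_0(g_b(o))=b$. Let $A_b\in\GL(V)$ be the action of the jet of $\bar g_b$ at $0$. The set
\[
\X=\{(b,A_bv)\mid b\in B,\ v\in\Sigma\}
\]
is a closed analytic submanifold of $B\times V$, of the same dimension as $X$. It contains the image by $J$ of the open set $\bigcup_bg_b(\Delta)$.

Fix $b$ and $j$, and let $g$ be the germ of $g_b\circ h^{-j}$ at $o$. The transverse chart $\pi=\bar g\circ\pi_0$ is defined, with values in $B$, on a connected neighbourhood $O$ of the whole disc $\Delta$. Near $o$, the analytic map $J^\pi_k$ equals $J\circ g$ and so takes values in $\X$. As $\X$ is closed and analytic, $J^\pi_k(O)\subset\X$. Moreover $J^\pi_k(\Delta)=\{b\}\times A_bA^{-j}\Lambda(\Delta)$. As $b$ and $j$ vary, the maps $J_k^\pi$ are thus local diffeomorphisms whose images cover $\X$. By Fact \ref{facttaut}, they transport the enhanced pair of $X$ to a well-defined one on $\X$, which has the stated properties.
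\end{proof}

\section{Global structure}\label{secglobal}

The goal of this section is the following result.

\begin{proposition}\label{propomega}
In all cases, $\Omega=M$.
\end{proposition}

By accessibility and mirror symmetry, it suffices to prove that $W^u(x)\subset\Omega$ for every $x\in\Omega$. So far we know this only for $x\in\Rec$.

\subsection{Case of a smooth center}

\begin{proof}[Proof of Proposition \ref{propomega} in the case (S)]
Let $x\in\Omega$ and $y\in W^u(x)$, and let $\delta_0$ be a reduction from a neighbourhood $U_0$ of $x$ to $\X$. We choose a foliation box $U$ of $W^u$ having $x$ and $y$ in one plaque. After shrinking $U_0$ and $U$, every plaque meets $U_0$, and $U$ has a transverse chart $\pi=(\pi',\pi'')$ such that $\pi'$ coincides on $U_0\cap U$ with the $B$-component of $\delta_0$. The map
\[
\delta=\ell\circ J^\pi_k\colon U\to B\times V
\]
is smooth on all of $U$, and it extends $\delta_0$ by Lemma \ref{lemred}. We call a point of $U$ \emph{good} if, near this point, $\delta$ is a reduction to $\X$. Good points form an open set which meets every plaque.

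\emph{A plaque contained in $\Omega$ consists of good points.} Let $z$ be a limit of good points in such a plaque. Let $\delta_1$ be a reduction to $X$ defined near $z$, and let $\pi_1$ be an analytic transverse chart near $\delta_1(z)$. Take a short path $c$ in the plaque from a good point $z'$ to $z$. Near $z'$, the reductions $\delta$ and $\delta_1$ differ by an isomorphism, which is analytic. So $\pi'=\psi\circ\pi_1\circ\delta_1$ near $z'$, for an analytic germ of diffeomorphism $\psi$. Both sides are constant along plaques, so this equality persists near $c$. By Lemma \ref{lemred},
\[
\delta=J_k^{\psi\circ\pi_1}\circ\delta_1\quad\text{near }c.
\]
The analytic map $J_k^{\psi\circ\pi_1}$ takes values in $\X$ near $\delta_1(z')$, hence near all of $\delta_1(c)$. It is a local isomorphism to $\X$ by Fact \ref{facttaut}. So $z$ is good, and the claim follows by connectedness.

The plaques meeting $\Rec$ lie in $\Omega$, and their union is dense in $U$. Since $\X$ is closed, $\delta(U)\subset\X$. By continuity, $\D\delta$ maps each of the three distributions into the corresponding one, and the first assertion of Lemma \ref{lemred} holds on all of $U$. In other words, each $D_i$ is $\delta$-related to a smooth vector field of $\X$. The map $\delta$ intertwines the flows of these fields, so \emph{its rank is constant along the integral curves of the $D_i$}. Concatenations of such curves join $y$ to every nearby plaque, and in particular to a good point. Hence $\delta$ is a submersion at $y$. The central distributions of $M$ and $\X$ have the same dimension, so $\delta$ is a reduction near $y$, and $y\in\Omega$.
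\end{proof}

\subsection{Case of a volume along the leaves}

We will show that Killing fields neither blow up nor lose rank along a leaf. In the case (V1), this requires a preliminary step.

\begin{lemma}\label{lemlevi}
In the case (V1), if $x\in\Omega$, the Levi map is immersive at every point of $W^u(x)$.
\end{lemma}
\begin{proof}
Let $s=\dim E^s$. We regard $\Lambda^sE^s$ as a line subbundle of $\Lambda^s\nu$, and we set
\[
L=(\Lambda^sE^s)^{\otimes(d+1)}\otimes\Lambda^dE^u,\qquad\mathcal V=\Lambda^{d+1}(\Lambda^s\nu).
\]
With $\nabla$ the Bott connection and $\tau$ a local section of $\Lambda^sE^s$, the formula
\[
\eta(\tau^{\otimes(d+1)}\otimes v_1\wedge\dots\wedge v_d)=\tau\wedge\nabla_{v_1}\tau\wedge\dots\wedge\nabla_{v_d}\tau
\]
defines an $f$-equivariant bundle map $\eta\colon L\to\mathcal V$. By the Pl\"ucker embedding, it is non-zero exactly where the Levi map is immersive. In particular it does not vanish on $\Omega$.

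Fix a smooth norm on the line bundle $L$, and let $c(x)$ be the norm of the action of $f$ on $L_x$. For $y\in W^u(x)$, let $l(y)$ be a continuous unit section of $L$ along the leaf. We define $\eta_x(y)\in\mathcal V_x$ as the parallel transport to $x$ of
\[
\Big(\prod_{j\geq1}\frac{c(f^{-j}y)}{c(f^{-j}x)}\Big)\,\eta(l(y)).
\]
The product converges uniformly for $x,y$ in a same plaque of a relatively compact foliation box. So $\eta_x(y)$ is continuous in $(x,y)$, up to the choice of sign. We have $\eta_{fx}(fy)=\pm c(x)^{-1}f_*\eta_x(y)$. The finite-dimensional spaces of functions $\mathcal F_x=\{\lambda\circ\eta_x\mid\lambda\in\mathcal V_x^*\}$ therefore satisfy $f^*\mathcal F_{fx}=\mathcal F_x$.

Suppose first that $x\in\Rec$, and let $x_j=f^{-j}(x)$ tend to $x$ along a subsequence. Choose bounded linear forms $\lambda_j$ with $\lambda_j(\eta_{x_j}(x_j))=1$. The functions $\lambda_j\circ\eta_{x_j}\circ f^{-j}\in\mathcal F_x$ tend pointwise to $1$, so $1\in\mathcal F_x$. Thus $\eta_x$ takes its values in an affine hyperplane missing $0$.

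The dimension $a$ of the linear span of the germ of $\eta_x$ at $x$ is a local invariant of the pair, since scalar factors do not affect it. It is thus constant on $\Omega$. For $x\in\Rec$, the leaf lies in $\Omega$ and the direction of $\eta_x$ is analytic, so the whole image of $\eta_x$ spans a space of dimension $a$. By the previous paragraph, this image then lies in the \emph{affine} span of any $a$ linearly independent values.

Now let $x\in\Omega$ and $y\in W^u(x)$. Choose $y_1,\dots,y_a\in W^u(x)$ such that the $\eta_x(y_i)$ are linearly independent. In a foliation box, approximate $(x,y,y_1,\dots,y_a)$ by tuples lying in one plaque and whose first point is in $\Rec$. In the limit, $\eta_x(y)$ lies in the affine span of the $\eta_x(y_i)$, which does not contain $0$.
\end{proof}

\begin{lemma}\label{lembound}
In the cases (V), let $\gamma\colon[0,1]\to M$ be a smooth path in an unstable leaf with $\gamma([0,1))\subset\Omega$. Let $\xi$ be a Killing field continued along $\gamma|_{[0,1)}$. Then, for every $r$, the $r$-jet of $\xi$ at $\gamma(t)$ remains bounded as $t\to1$.
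\end{lemma}
\begin{proof}
Suppose that $\sigma$ is rigid, and let $r$ be large. The lift $\xi^{(r+1)}$ lies in $\Ker\D\sigma^{r+1}$, which projects injectively to $TF^rM$. Using a compact set of frames that covers $M$, we obtain a uniform bound $\|j^{r+1}\xi\|\leq C\|j^r\xi\|$. Gronwall's lemma concludes.

In the case (V1), let $\pi$ be a transverse chart near $\gamma(1)$. For $t$ close to $1$, the germ of $\xi$ at $\gamma(t)$ projects to a germ of vector field at $\pi(\gamma(1))$ which does not depend on $t$. By \eqref{eqnat}, this germ induces a smooth vector field $\hat\xi$ near $\{\pi(\gamma(1))\}\times\mathrm{Gr}(\R^q)$, and $\D J^\pi(\xi)=\hat\xi\circ J^\pi$. By Lemma \ref{lemlevi}, $\D J^\pi$ has a smooth left inverse near $\gamma(1)$. So the germs of $\xi$ are those of a vector field which is smooth near $\gamma(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propomega} in the cases (V)]
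Let $\gamma$ be as in Lemma \ref{lembound}. We have to show that $\gamma(1)\in\Omega$. Continuing the fields of $\q=\q_{\gamma(0)}$ along $\gamma$ gives evaluation maps $\ev_t\colon\q\to E^u_{\gamma(t)}$ for $t<1$. They are bounded by Lemma \ref{lembound}. The identity $\mu(w)=1$ of Lemma \ref{lemone} persists along $\gamma$ by analyticity, and $\mu$ is continuous at $\gamma(1)$. So $\|\Lambda^d\ev_t\|$ is bounded below. The $d$ singular values of $\ev_t$ are therefore bounded below, and there is a bounded smooth family $\xi_t\in\q$ with $\ev_t(\xi_t)=\dot\gamma(t)$.

Let $r$ be as in Proposition \ref{propgromov}. We lift $\gamma$ to $F^rM$ by solving $\dot p=\xi_t^{(r)}(p)$. In a trivialization near $\gamma(1)$, this is a right-invariant differential equation on $\GL^r$, whose coefficients are bounded by Lemma \ref{lembound}. So $p(t)$ converges to a frame at $\gamma(1)$. The $\xi_t$ are Killing fields, so $\sigma^r(p(t))$ is constant. The first assertion of Proposition \ref{propgromov} now gives $\gamma(1)\in\Omega$.
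\end{proof}

\section{Completeness of the structure}\label{seccomplete}

In this section we are in one of the cases (V), or in the case (S) with $K=0$. By Proposition \ref{propomega} and Lemma \ref{lemred}, $(M,\sigma)$ is then everywhere locally isomorphic to $X$, and in particular analytic. Let $(\tilde M,\tilde\sigma)$ be its universal cover.

\begin{proposition}\label{propcomplete}
Every germ of local automorphism of $(\tilde M,\tilde\sigma)$ extends to a global automorphism.
\end{proposition}

The following spaces of one-forms take the place of geodesics.

\begin{lemma}\label{lemforms}
Each unstable leaf $W$ carries a finite-dimensional space $\E(W)$ of analytic one-forms, spanning all its cotangent spaces, with the following property. A local automorphism sending $x$ to $x'$ pulls back the germs at $x'$ of $\E(W^u(x'))$ to the germs at $x$ of $\E(W^u(x))$.
\end{lemma}
\begin{proof}
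In the cases (V), the fields of $\q_x$ extend along the simply connected leaf $W=W^u(x)$, and they span its tangent spaces. We let $\E(W)$ be spanned by the forms $\mu(\xi_1,\dots,\xi_{d-1},\cdot)$ with $\xi_i\in\q_x$.

In the case (S), we continue an analytic transverse chart $\pi$ along $W$. We let $\E(W)$ be spanned by the differentials of the components of the immersion $\Lambda^\pi_k|_W$. The action in \eqref{eqnat} is linear, so this space does not depend on $\pi$ and has the required invariance.
\end{proof}

\begin{lemma}\label{lemconv}
Let $\gamma\colon[0,1)\to W$ be a smooth path in an unstable leaf, such that $\alpha(\dot\gamma)$ is bounded for every $\alpha\in\E(W)$. Then $\gamma(t)$ converges in $W$ as $t\to1$.
\end{lemma}
\begin{proof}
There are constants $\varepsilon,C>0$ and, for each $z\in M$, forms $\alpha^z_1,\dots,\alpha^z_d\in\E(W^u(z))$ such that
\[
\|v\|\leq\sum_i|\alpha^z_i(v)|\leq C\|v\|\quad\text{for all }v\text{ tangent to }W^u_\varepsilon(z).
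\]
Indeed, we choose such forms at one point, transport them to the nearby points by the automorphisms $g_z$ of Proposition \ref{propgromov}, and use the compactness of $M$.

Let $z_j=f^{-j}(\gamma(0))$. The forms $\beta^j_i=(f^{-j})^*\alpha_i^{z_j}$ belong to $\E(W)$. They tend to $0$ at each point of $W$ as $j\to\infty$, so they tend to $0$ in the finite-dimensional space $\E(W)$. By the hypothesis on $\gamma$, we thus have $\sup_t\sum_i|\beta^j_i(\dot\gamma(t))|<\varepsilon/2$ for $j$ large. The path $f^{-j}\circ\gamma$ then has speed less than $\varepsilon/2$ as long as it stays in $W^u_\varepsilon(z_j)$. So it never leaves this ball, and it converges.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propcomplete}]
The leaves of $\tilde M$ project diffeomorphically to those of $M$, so both lemmas hold in $\tilde M$. We first show that a germ of automorphism $\varphi_0$ can be continued along any smooth path $\gamma\colon[0,1]\to\tilde M$ in an unstable leaf. Suppose that the continuation $\varphi_t$ exists for $t<t_0$, and let $\gamma'(t)=\varphi_t(\gamma(t))$. For $\alpha'\in\E(W^u(\gamma'(0)))$, analytic continuation shows that $\varphi_t^*\alpha'$ is the germ of a fixed form $\alpha\in\E(W^u(\gamma(0)))$. So $\alpha'(\dot\gamma')=\alpha(\dot\gamma)$ is bounded, and $\gamma'$ extends continuously to $t_0$ by Lemma \ref{lemconv}.

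Let $\g$ and $\g'$ be the algebras of Killing fields of small balls around $\gamma(t_0)$ and $\gamma'(t_0)$. Choose $t_1<t_0$ such that both paths stay in these balls on $[t_1,t_0]$. The germs $\varphi_t$ for $t_1\leq t<t_0$ all induce the same isomorphism $\iota\colon\g\to\g'$. Choose a smooth family $(\xi_t)_{t\in[t_1,t_0]}$ in $\g$ with $\xi_t(\gamma(t))=\dot\gamma(t)$. Then $\gamma$ and $\gamma'$ are integral curves of $\xi_t$ and $\iota(\xi_t)$ on the closed interval. The flows $\Psi_t$ and $\Psi'_t$ of these fields, started at time $t_1$, are thus defined near $\gamma(t_1)$ and $\gamma'(t_1)$ up to time $t_0$. Their actions on $\g$ and $\g'$ solve linear equations which correspond under $\iota$. So the germ of automorphism $\chi_t=\Psi'_t\circ\varphi_{t_1}\circ\Psi_t^{-1}$ at $\gamma(t)$ also induces $\iota$, and
\[
\partial_t\chi_t=\iota(\xi_t)\circ\chi_t-\D\chi_t(\xi_t)=0.
\]
Hence $(\chi_t)$ continues $\varphi_{t_1}$ up to $t_0$ included. The continuation therefore exists on $[0,1]$.

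The germs of local automorphisms of $\tilde M$ form an \'etale space over $\tilde M$, which is Hausdorff by analyticity. By what precedes, its mirror statement and Lemma \ref{lemcover}, each component of this space covers $\tilde M$. As $\tilde M$ is simply connected, every germ extends to a local isomorphism defined on all of $\tilde M$. The inverse germ extends too, and the two extensions are mutually inverse by analyticity.
\end{proof}

\section{Conclusion}\label{secconclusion}

\subsection{End of the proofs of Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}}

Under the hypotheses of Section \ref{seccomplete}, $G=\Aut(\tilde M,\tilde\sigma)$ is a Lie group by Proposition \ref{propgromov}. It is transitive by local homogeneity and Proposition \ref{propcomplete}, so $\tilde M=G/H$ with $H$ the stabilizer of a point. The group $G$ preserves the distributions contained in $\tilde\sigma$. It contains the deck group $\Gamma$, which is discrete since it acts properly discontinuously. It also contains a lift $g$ of $f$, which normalizes $\Gamma$. So $f$ is algebraic. The cases (V) give the first case of Theorem \ref{thmA} and all of Theorem \ref{thmC}. The case (S) gives the third assertion of Theorem \ref{thmB}.

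In the case (S) with $K$ arbitrary, Proposition \ref{propomega} gives a reduction $\delta$ to $X$ near every point, and $K=\Ker\D\delta$ by Lemma \ref{lemred}. So $K^s$ and $K^u$ are smooth subbundles and $K$ is integrable. The distributions $E^s\oplus K^u$ and $K^s\oplus E^u$ are the preimages of the two foliations of $X$. This proves Theorem \ref{thmB}. If the Levi form is non-degenerate at one point, then $K$ vanishes there, hence everywhere. This proves the second case of Theorem \ref{thmA}. \qed

\subsection{Proof of Corollary \ref{corD}}

Let $f_j\to f_0$ in the $\mathcal C^1$-topology, each $f_j$ having smooth distributions and no wandering point. The distributions and the local stable and unstable leaves of $f_j$ converge uniformly to those of $f_0$. By Theorem \ref{thmB}, it suffices to show that, for $j$ large, $f_j$ is accessible and its bundle $K_j$ is zero.

Accessibility follows from a classical degree argument (see \cite{ps}). Take the family of Fact \ref{factsuss} for $f_0$ at a point $x$, and project its $su$-fields orthogonally to $E^s_j$ or $E^u_j$. The resulting maps $\tau\mapsto\Phi^j_\tau(x)$ converge uniformly to $\tau\mapsto\Phi_\tau(x)$ near $0$. So their images contain a fixed neighbourhood of $x$ for $j$ large. Finitely many such neighbourhoods cover $M$, which is connected.

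Suppose now, by symmetry, that $K^u_j\neq0$ along a subsequence, and let $\K^u_j$ be the corresponding foliation. Fix a point $x$ where the Levi form of $f_0$ is non-degenerate. The distributions are equicontinuous and their angles are bounded below. So there is $C$, independent of $j$ and of the small number $\varepsilon$, with the following property for the leaves of $f_j$: if $y\in W^u_\varepsilon(x)$ and $z\in W^s_\varepsilon(x)$, then $W^s_{2C\varepsilon}(y)$ and $W^u_{2C\varepsilon}(z)$ have at most one common point, which lies in $W^s_{C\varepsilon}(y)\cap W^u_{C\varepsilon}(z)$.

The foliation $\K^u_j$ is invariant and expanded, so its leaves are unbounded in the unstable leaves. There is thus a path $c$ in $\K^u_j(x)\cap W^u_\varepsilon(x)$ from $x$ to a point $y_j$ at distance $\varepsilon$. Let $(z_t)$ be a path in $W^s_\varepsilon(x)$ starting at $x$. Consider the times $t$ for which $W^u_{C\varepsilon}(z_t)$ meets all the discs $W^s_{C\varepsilon}(c(\tau))$, along a path contained in $\K^u_j(z_t)$. They form a closed set containing $0$. This set is also open, because $W^s$ and $\K^u_j$ are complementary foliations inside the leaves of $E^s_j\oplus K^u_j$. Hence $W^s_{C\varepsilon}(y_j)$ meets $W^u_{C\varepsilon}(z)$ for every $z\in W^s_\varepsilon(x)$.

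A limit $y\neq x$ of the $y_j$ has the same property for $f_0$. In a transverse chart $\pi$ of $f_0$, the local stable leaves of $x$ and $y$ then project to the same germ of submanifold, so $J^\pi(x)=J^\pi(y)$. For $\varepsilon$ small, this contradicts the injectivity of the Levi map near $x$. \qed

\subsection{Proof of Proposition \ref{propE}}

The construction is a branched version of the classical action of $\mathrm{SL}_2(\R)$ induced from an action of its triangular subgroup on a solvmanifold. By Dirichlet's unit theorem in a totally real cubic field, there is a lattice $\mathcal O\subset\R^3$ preserved by two matrices
\[
A=\diag(e^{a},e^{a_1},e^{-a_2})\quad\text{and}\quad B=\diag(e^{-b},e^{b_1},e^{-b_2}),\qquad a,b,a_i,b_i>0.
\]
Let
\[
Y=\{(x,y,p,r,v_1,v_2)\in\R^6\mid x^3p-yr=1\}.
\]
The commuting fields $y\partial_p+x^3\partial_r$, $\partial_{v_1}$ and $\partial_{v_2}$ make $Y$ a principal $\R^3$-bundle over the punctured $(x,y)$-plane. So $Y/\mathcal O$ is a torus bundle over this plane. The maps
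\begin{align*}
F_A&=(e^{-a/3}x,\ y,\ e^{a}p,\ r,\ e^{a_1}v_1,\ e^{-a_2}v_2),\\
F_B&=(x,\ e^{b}y,\ p,\ e^{-b}r,\ e^{b_1}v_1,\ e^{-b_2}v_2)
\end{align*}
commute, and they normalize the action of $\R^3$ through $A$ and $B$. They thus act on $Y/\mathcal O$. The map $F_AF_B^{-1}$ contracts the plane, so $M=(Y/\mathcal O)/\langle F_AF_B^{-1}\rangle$ is a closed connected five-manifold. Both $F_A$ and $F_B$ induce the same diffeomorphism $f$ of $M$.

The vector fields
\[
U=x^3\partial_y+r\partial_p,\qquad S=y\partial_x+3x^2p\,\partial_r,\qquad Z=x\partial_x-3y\partial_y-3p\partial_p+3r\partial_r
\]
are tangent to $Y$ and invariant under $\R^3$. With $\partial_{v_1}$ and $\partial_{v_2}$ they form a frame of $Y$. In the order $(U,\partial_{v_1},Z,S,\partial_{v_2})$, the maps $F_A$ and $F_B$ multiply this frame by the constants
\[
(e^a,e^{a_1},1,e^{-a/3},e^{-a_2})\quad\text{and}\quad(e^b,e^{b_1},1,e^{-b},e^{-b_2}).
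\]
The connection making the frame parallel therefore descends to an $f$-invariant connection on $M$. The analytic distributions $E^u=\langle U,\partial_{v_1}\rangle$, $E^c=\langle Z\rangle$ and $E^s=\langle S,\partial_{v_2}\rangle$ descend as well.

Fix a compact subset of $Y/\mathcal O$ that covers $M$. At each of its points, $f^j$ for $j\geq0$ is represented by a map $F_A^{i}F_B^{j-i}$ sending this point back into the compact set. If $i$ or $j-i$ were very negative, this map would strongly expand, or strongly contract, both $x$ and $y$, which is impossible. So $i$ and $j-i$ are uniformly bounded below. Hence $f$ is partially hyperbolic with the above splitting.

We have $[U,S]=x^2Z$, and the $\partial_{v_i}$ commute with the frame. So the Levi form vanishes exactly on $\{x=0\}$. On this hypersurface, $[S,[S,[U,S]]]=2y^2Z\neq0$. Thus $E^s\oplus E^u$ is everywhere bracket-generating, and $f$ is accessible. Since the Levi form vanishes at some points but not at all of them, $f$ satisfies neither the conclusion of Theorem \ref{thmB} nor that of Theorem \ref{thmC}. \qed

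\begin{thebibliography}{FMMV21}

\bibitem[AM21]{am} S. Allout and K. Moghaddamfar, \emph{On partially hyperbolic diffeomorphisms in dimension three via a notion of autonomous dynamics}, arXiv:2110.01735.

\bibitem[Alm20]{almeida} U. N. Matos de Almeida, \emph{Some Anosov actions which are affine}, arXiv:2003.03883.

\bibitem[BER99]{ber} M. S. Baouendi, P. Ebenfelt and L. P. Rothschild, \emph{Real submanifolds in complex space and their mappings}, Princeton University Press, 1999.

\bibitem[BFL92]{bfl} Y. Benoist, P. Foulon and F. Labourie, \emph{Flots d'Anosov \`a distributions stable et instable diff\'erentiables}, J. Amer. Math. Soc. 5 (1992), 33--74.

\bibitem[BL93]{bl} Y. Benoist and F. Labourie, \emph{Sur les diff\'eomorphismes d'Anosov affines \`a feuilletages stable et instable diff\'erentiables}, Invent. Math. 111 (1993), 285--308.

\bibitem[Bri75]{brin} M. Brin, \emph{Topological transitivity of one class of dynamic systems and flows of frames on manifolds of negative curvature}, Funct. Anal. Appl. 9 (1975), 8--16.

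\bibitem[CPRH21]{cpr} P. Carrasco, E. Pujals and F. Rodriguez Hertz, \emph{Classification of partially hyperbolic diffeomorphisms under some rigid conditions}, Ergodic Theory Dynam. Systems 41 (2021).

\bibitem[DG91]{dg} G. D'Ambra and M. Gromov, \emph{Lectures on transformation groups: geometry and dynamics}, Surveys in Differential Geometry 1 (1991), 19--111.

\bibitem[FMMV21]{fmv} E. Falbel, M. Mion-Mouton and J. M. Veloso, \emph{Cartan connections and path structures with large automorphism groups}, arXiv:2105.02090.

\bibitem[Fan05]{fang} Y. Fang, \emph{Geometric Anosov flows of dimension five with smooth distributions}, J. Inst. Math. Jussieu 4 (2005), 333--362.

\bibitem[Ghy87]{ghys} \'E. Ghys, \emph{Flots d'Anosov dont les feuilletages stables sont diff\'erentiables}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987), 251--270.

\bibitem[Gro88]{gromov} M. Gromov, \emph{Rigid transformations groups}, in G\'eom\'etrie diff\'erentielle (Paris, 1986), Hermann, 1988, 65--139.

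\bibitem[Kob72]{kobayashi} S. Kobayashi, \emph{Transformation groups in differential geometry}, Springer, 1972.

\bibitem[LXZ26]{lxz} M. Leguil, D. Xu and J. Zhang, \emph{Extremal distributions of partially hyperbolic systems: the Lipschitz threshold}, arXiv:2604.01100.

\bibitem[Mer21]{merker} J. Merker, \emph{Equivalences of PDE systems associated to degenerate para-CR structures: foundational aspects}, arXiv:2101.05559.

\bibitem[MM20]{mm} M. Mion-Mouton, \emph{Partially hyperbolic diffeomorphisms and Lagrangian contact structures}, arXiv:2002.10720.

\bibitem[PS97]{ps} C. Pugh and M. Shub, \emph{Stably ergodic dynamical systems and partial hyperbolicity}, J. Complexity 13 (1997), 125--179.

\bibitem[Sin60]{singer} I. M. Singer, \emph{Infinitesimally homogeneous spaces}, Comm. Pure Appl. Math. 13 (1960), 685--697.

\bibitem[Sus73]{sussmann} H. J. Sussmann, \emph{Orbits of families of vector fields and integrability of distributions}, Trans. Amer. Math. Soc. 180 (1973), 171--188.

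\bibitem[Tan85]{tanaka} N. Tanaka, \emph{On affine symmetric spaces and the automorphism groups of product manifolds}, Hokkaido Math. J. 14 (1985), 277--351.

\bibitem[Zai97]{zaitsev} D. Zaitsev, \emph{Germs of local automorphisms of real-analytic CR structures and analytic dependence on $k$-jets}, Math. Res. Lett. 4 (1997), 823--842.

\end{thebibliography}

\end{document}
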